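\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{\bf Definition}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{example}{\bf Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Exponentially slow Langevin dynamics from a random start]{Exponentially slow Langevin dynamics from a random start in spherical spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider spherical spin glasses whose interactions have degree at least four and whose Parisi measure at zero temperature is nondegenerate 1-RSB. We prove that, at every positive temperature, Langevin dynamics started from a uniform point needs time $e^{cN}$ to acquire a macroscopic overlap with the ground state. For tensor PCA, we prove that the annealed Franz--Parisi barrier bounds the recovery time from the same start, whatever the noise. Both results follow from a comparison inequality for reversible diffusions that holds on all time scales and assumes nothing about mixing.
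\end{abstract}

\maketitle

\section{Introduction and main results}

Fix integers $s\geq p\geq 4$ and a polynomial $\xi(q)=\sum_{k=p}^s c_k^2q^k$ with $\xi(1)=1$. On the unit sphere $S$ of $\mathbb R^N$, consider the Hamiltonian
\[
H(x)=\sqrt N\sum_{k=p}^s c_k\sum_{1\leq i_1,\dots,i_k\leq N}g_{i_1,\dots,i_k}x_{i_1}\cdots x_{i_k},
\]
where the $g_{i_1,\dots,i_k}$ are independent standard Gaussian variables. Its covariance is $\E H(x)H(x')=N\xi(x\cdot x')$. The choice $\xi(q)=\lambda q^p+(1-\lambda)q^s$ gives the $p+s$ model, whose zero temperature phase diagram was determined by Auffinger and Zhou \cite{AZ}. We write
\[
M_N=\max_{x\in S}H(x).
\]

For a smooth function $U$ on $S$, let $X^U=(X^U_t)_{t\geq0}$ be the diffusion with generator
\[
\mathcal L^U=\frac1N\big(\Delta+\nabla U\cdot\nabla\big),
\]
started from a uniform point that is independent of everything else. Here $\Delta$ and $\nabla$ are taken on the sphere. The process $X^{\beta H}$ is \emph{Langevin dynamics} at inverse temperature $\beta$, with the usual unit of time. It is reversible for the Gibbs measure $G_\beta(dx)\propto e^{\beta H(x)}dx$.

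One of the main reasons to classify Parisi measures is the belief that their structure decides whether the ground state can be found efficiently. When the support is all of $[0,1]$, an algorithm of Subag \cite{Sub21} approximates $M_N$ in polynomial time. When the support has a gap, natural dynamics should need exponential time. Exponential lower bounds for Langevin dynamics are known from a worst-case or equilibrium start, where the process is placed in a trap. They say nothing about a process that starts from a uniform point and slides downhill in free energy. In this paper we prove an exponential lower bound for that process.

We first describe the phase in which we work. Let $z>0$ solve
\begin{equation}\label{eq:z}
\frac1{\xi'(1)}=\frac{1+z}{z^2}\log(1+z)-\frac1z,
\end{equation}
and set
\[
\chi=\frac1{\sqrt{(1+z)\xi'(1)}},\qquad \gamma=z\chi,\qquad L(q)=\chi+\gamma(1-q),\qquad E_*=\gamma+\chi\xi'(1).
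\]
Define
\[
g(q)=\int_0^q\int_0^t\frac{dr}{L(r)^2}\,dt-\xi(q).
\]
These choices give $g(0)=g'(0)=g(1)=g'(1)=0$. By \cite[Theorem 2]{ChenSen}, the Parisi measure at zero temperature is the 1-RSB measure $\gamma\one_{[0,1)}(q)dq+\chi\delta_1$ exactly when $g\geq0$ on $[0,1]$. In that case $M_N/N\to E_*$.

\begin{definition}[Nondegenerate 1-RSB]
The model is nondegenerate 1-RSB if $g>0$ on $(0,1)$ and $g''(1)>0$.
\end{definition}

This class contains every pure model with $p\geq4$, and the $p+s$ model for every $\lambda\in[0,1]$ when $4\leq p<s\leq2p$; see Section \ref{sec:examples}. Put
\[
a_p=\frac{p-3}{p-1}.
\]
Our main result is the following.

\begin{theorem}[Exponential time to reach the ground state]\label{thm:main}
Let $p\geq4$ and let $\xi$ be nondegenerate 1-RSB. For every $\beta>0$ and $\rho>0$ there is $c>0$ such that, for every $a\in(0,a_p)$, with probability tending to one,
\[
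|\sigma\cdot X^{\beta H}_t|<\rho\quad\text{for all } t\leq e^{cN}\text{ and all }\sigma\in S\text{ with }H(\sigma)\geq M_N-N^a.
\]
In particular, $H(X^{\beta H}_t)<M_N-N^a$ for all $t\leq e^{cN}$.
\end{theorem}

\begin{remark}
The time scale is optimal up to the value of $c$. The oscillation of $H$ is $O(N)$ with high probability. Hence the spectral gap and the Gibbs mass of a cap $\mathcal A$ of fixed radius around the ground state are both at least $e^{-CN}$, and the uniform measure has density at most $e^{CN}$ with respect to $G_\beta$. From equilibrium, the probability of avoiding $\mathcal A$ up to time $t$ is at most $\exp(-t\cdot\mathrm{gap}\cdot G_\beta(\mathcal A))$. So $\mathcal A$ is reached by time $e^{C'N}$.
\end{remark}

In the pure models the low temperature Gibbs measure is known to sit around the highest critical points. Theorem \ref{thm:main} then shows that mixing from a random start is exponentially slow.

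\begin{corollary}\label{cor:mixing}
Let $\xi(q)=q^p$ with $p\geq4$. For all large $\beta$ there is $c>0$ such that, in probability,
\[
\inf_{t\leq e^{cN}}\big\|\P(X^{\beta H}_t\in\cdot\,|\,H)-G_\beta\big\|_{\mathrm{TV}}\longrightarrow1.
\]
\end{corollary}

Our method also applies when the target is planted. Let $v$ be uniform on $S$, let $h>0$, and set
\begin{equation}\label{eq:spiked}
H_v(x)=H^0(x)+hN(v\cdot x)^p.
\end{equation}
We assume only that the noise $H^0$ is smooth, is independent of $v$, and satisfies $\max_S|\nabla H^0|\leq\Lambda N$ for a constant $\Lambda$. Tensor PCA is the case where $H^0$ is a pure $p$-spin Hamiltonian; the gradient bound then holds outside an event of probability $e^{-N}$. The annealed Franz--Parisi potential of \eqref{eq:spiked} is
\[
\varphi(r)=-\tfrac12\log(1-r^2)-\beta hr^p.
\]
It is positive for small $r>0$, however large $\beta$ and $h$ are.

\begin{theorem}[The Franz--Parisi barrier from a random start]\label{thm:spike}
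Let $p\geq4$ and $\beta>0$, and write $X=X^{\beta H_v}$.
\begin{enumerate}
\item[(i)] Fix $h>0$, and let $\rho\in(0,1)$ be such that $\varphi>0$ on $(0,\rho]$. For every $c<\varphi(\rho)$ and $a\in(0,a_p)$, and all large $N$,
\[
\P\Big(\sup_{t\leq e^{cN}}|v\cdot X_t|\geq\rho\Big)\leq e^{-N^a}.
\]
\item[(ii)] Let $h=N^\vartheta$ with $0<\vartheta<(p-3)/2$. There is $c>0$ such that, with probability tending to one,
\[
|v\cdot X_t|\leq N^{-\vartheta/(p-2)}\quad\text{for all }t\leq\exp\big(cN^{1-2\vartheta/(p-2)}\big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
When $H^0=0$, the overlap $v\cdot X_t$ is a one-dimensional diffusion in the potential $N\varphi$. In that case the height of the first barrier of $\varphi$ in (i), and the power of $N$ in (ii), are the true exponents of the escape time. Theorem \ref{thm:spike} says that no noise can lower them.
\end{remark}

\begin{remark}[What is not proved]
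Gamarnik, Jagannath and Wein \cite{GJW} conjectured that Langevin dynamics needs exponential time to become nearly optimal. Theorem \ref{thm:main} gives the conjectured time scale, but its energy window is $N^a$ rather than $\delta N$. The exponent $a_p$ tends to one as $p\to\infty$ and never equals one. We do not treat $p\leq3$, nor the 2-RSB, 1-FRSB and 2-FRSB phases of \cite{AZ}. Ben Arous, Gheissari and Jagannath \cite{BGJ} conjectured that recovery from a uniform start fails for all $\vartheta<(p-2)/2$. Theorem \ref{thm:spike} proves this for $\vartheta<(p-3)/2$ and does not cover the remaining interval.
\end{remark}

We end this section with a discussion of earlier work and of the new ingredient. Exponentially small spectral gaps for spherical spin glasses were proved by Gheissari and Jagannath \cite{GJ} and by Ben Arous and Jagannath \cite{BJ}. In planted models, free energy wells trap a process started from a Gibbs measure \cite{BGJ}. Bandeira et al.\ \cite{FPcrit} related such wells to the annealed version of the potential of Franz and Parisi \cite{FP}. All these arguments compare the process with a stationary one. At low temperature the uniform measure has exponentially large density with respect to the stationary law, and this factor overwhelms the barrier.

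From a uniform start, the known obstructions rest on the stability of the trajectory under perturbations of the disorder \cite{GJW,HS1,Sel,HS3}. They give macroscopic energy gaps, which we do not. On the other hand, the stability estimates deteriorate exponentially in time, and those results concern dimension-free time scales. For planted clique, Chen, Mossel and Zadik \cite{CMZ} proved lower bounds for the Metropolis process started from the empty set, by arguments adapted to that model.

The novelty here is to compare two \emph{nonstationary} processes, with potentials $U$ and $U+V$, without coupling their trajectories. Girsanov's formula would charge a cost $|\nabla V|^2$ per unit of time, which is useless over exponential times. Proposition \ref{prop:compare} instead charges $V$ against the free energy dissipated by the unperturbed process. The total dissipation is at most the oscillation of $U$, however long the process runs. If $V$ is attached to a random direction, it is small wherever this dissipation takes place. The proof is an energy estimate with Picone-type test functions; see \cite{AH} for this classical device.

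To apply the comparison to the spin glass, we use the Kac--Rice formula to view a high local maximum as a planted direction. This computation follows \cite{ABC,AB,BSZ}. Bounding the conditioned Hamiltonian on bands by a Parisi functional, as we do in Lemma \ref{lem:band}, is an idea of Huang and Sellke \cite{HS2}.

\section{Examples}\label{sec:examples}

In this section we give a simple test for the hypothesis of Theorem \ref{thm:main} and apply it to the $p+s$ model.

\begin{lemma}\label{lem:convex}
If $(\xi'')^{-1/2}$ is strictly convex on $(0,1]$, then $\xi$ is nondegenerate 1-RSB.
\end{lemma}

\begin{proof}
On $(0,1]$, the function $g''=L^{-2}-\xi''$ has the sign of the strictly convex function $(\xi'')^{-1/2}-L$. So it has at most two zeros. Since $g$ has double zeros at $0$ and $1$, Rolle's theorem gives two zeros of $g''$ in $(0,1)$. Strict convexity then forces $g''(1)>0$. A zero of $g$ in $(0,1)$ would give a third zero of $g''$. Hence $g$ has constant sign on $(0,1)$, and this sign is positive because $g''(0)=L(0)^{-2}>0$.
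\end{proof}

\begin{example}
The pure model $\xi(q)=q^p$ satisfies Lemma \ref{lem:convex}.
\end{example}

\begin{example}
Let $\xi(q)=\lambda q^p+(1-\lambda)q^s$. Put $i=p-2$ and $j=s-2$, and write $\xi''=A+B$ with $A$ proportional to $q^i$ and $B$ proportional to $q^j$. The second derivative of $(\xi'')^{-1/2}$ has the sign of
\[
q^2\big(3(\xi''')^2-2\xi''\xi''''\big)=i(i+2)A^2+j(j+2)B^2+2\big[3ij-i(i-1)-j(j-1)\big]AB.
\]
The bracket is concave in $j$ and is nonnegative at $j=i$ and at $j=2i+2$. Thus Theorem \ref{thm:main} applies for all $\lambda\in[0,1]$ when $4\leq p<s\leq2p$.
\end{example}

\begin{example}
The function $g$ depends continuously on $\lambda$ in $C^2[0,1]$, and always $g''(0)>0$. So nondegeneracy is an open condition on $\lambda$. For any $s>p\geq4$, Theorem \ref{thm:main} therefore applies when $\lambda$ is close to $0$ or to $1$.
\end{example}

The remaining sections contain the proofs. Section \ref{sec:compare} establishes the comparison inequality. Section \ref{sec:spike} deduces Theorem \ref{thm:spike}. Section \ref{sec:1rsb} studies the top of the 1-RSB landscape and proves Theorem \ref{thm:main} and Corollary \ref{cor:mixing}. Constants denoted by $C$ do not depend on $N$ and may change from line to line. We write $dx$ for the uniform probability measure on $S$.

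\section{A comparison inequality for reversible diffusions}\label{sec:compare}

Fix a smooth function $U$ on $S$ and a time $T\geq1$. Set
\[
F=\max U-\min U,\qquad \tau=T/N,\qquad \pi(dx)=e^{U(x)}dx,\qquad f=e^{-U}.
\]
The measure $\pi$ is not normalized, and $f\pi$ is the initial law. Let $u$ be the smooth solution of $u-T\mathcal L^Uu=f$. For every test function $\phi$,
\begin{equation}\label{eq:u}
\int\big(u\phi+\tau\nabla u\cdot\nabla\phi\big)d\pi=\int f\phi\,d\pi .
\end{equation}
By reversibility, $\mu=u\pi$ is the law of $X^U$ at an independent exponential time of mean $T$. By the maximum principle, $\min f\leq u\leq\max f$. Define
\[
\nu=\big(1+\tau|\nabla\log u|^2\big)\,\mu .
\]
The second term of $\nu$ records where $X^U$ dissipates free energy. Take $\phi=\log u$ in \eqref{eq:u}. Since $f\pi$ and $u\pi$ are probability measures and $\log u$ has oscillation at most $F$, we obtain
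\begin{equation}\label{eq:mass}
\nu(S)=1+\int(f-u)\log u\,d\pi\leq1+F.
\end{equation}
This bound does not depend on $T$.

\begin{proposition}\label{prop:compare}
For every smooth $V$, every Borel set $\mathcal A\subset S$ and every $\eps\in(0,1/4]$,
\[
\E\Big[1-\exp\Big(-\int_0^T\one_{\mathcal A}(X^{U+V}_t)\,dt\Big)\Big]
\leq4e^{\eps F/2}\Big(\int_{\{|V|>\sqrt\eps\}}e^{|V|}d\nu+T\int_{\mathcal A}e^Vd\mu\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $\mathcal B=\{|V|>\sqrt\eps\}$. Define a bounded function $k\geq0$ by
\[
e^Vk=\one_{\mathcal B}\,e^{|V|}\big(1+\tau|\nabla\log u|^2\big)+Te^V\one_{\mathcal A}.
\]
Then $\int e^Vk\,d\mu$ is the quantity in parentheses in the statement.

Run $X^{U+V}$ with two alarms, one ringing at rate $1/T$ and the other at rate $k(X^{U+V}_t)/T$. Let $w$ solve $(1+k)w-T\mathcal L^{U+V}w=fe^{-V}$. This function is bounded and nonnegative, belongs to $H^1(S)$, and satisfies
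\begin{equation}\label{eq:w}
\int e^V\big((1+k)w\phi+\tau\nabla w\cdot\nabla\phi\big)d\pi=\int f\phi\,d\pi .
\end{equation}
The generator $\mathcal L^{U+V}$ is symmetric in $L^2(e^V\pi)$, and the initial law has density $fe^{-V}$ with respect to $e^V\pi$. By the Feynman--Kac formula, the probability that the second alarm rings first is
\[
J=\int e^Vkw\,d\pi.
\]
The first alarm is silent up to time $T$ with probability $e^{-1}$, and $k/T\geq\one_{\mathcal A}$. So the left side of the statement is at most $eJ$.

To bound $J$, set $\theta=1-\eps$ and
\[
Z=w^2u^{-\theta},\qquad P=\sqrt\tau\,u^{-\theta/2}\nabla w,\qquad Q=\sqrt\tau\,wu^{-\theta/2}\nabla\log u .
\]
Take $\phi=wu^{-\theta}$ in \eqref{eq:w} and $\phi=w^2u^{-1-\theta}$ in \eqref{eq:u}. This gives
\begin{align*}
\int e^V\big((1+k)Z+|P|^2-\theta P\cdot Q\big)d\pi&=\int fu^\eps\,\frac wu\,d\pi,\\
\int\big(Z+2P\cdot Q-(1+\theta)|Q|^2\big)d\pi&=\int fu^\eps\Big(\frac wu\Big)^2d\pi .
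\end{align*}
Subtract $\theta$ times the second identity from twice the first. Since $2t-\theta t^2\leq1/\theta\leq2$ for all real $t$, we get
\begin{equation}\label{eq:energy}
\int\Big[\big(2e^V(1+k)-\theta\big)Z+2e^V|P|^2-2\theta(e^V+1)P\cdot Q+\theta(1+\theta)|Q|^2\Big]d\pi\leq2(\max f)^\eps .
\end{equation}
Minimizing over $P$, and using $(e^V+1)^2/(2e^V)=2+2\sinh^2(V/2)$, we see that the last three terms in the bracket add up to at least
\[
\theta\big(\eps-2\theta\sinh^2(V/2)\big)|Q|^2 .
\]

Outside $\mathcal B$ we have $|V|\leq\sqrt\eps\leq1/2$. There $2\sinh^2(V/2)\leq V^2\leq\eps$ and $2e^V\geq1\geq\theta$, so the bracket in \eqref{eq:energy} is at least $e^VkZ$. On $\mathcal B$ we use $2\sinh^2(V/2)\leq e^{|V|}$ and $|Q|^2=\tau|\nabla\log u|^2Z$. The negative terms are then at most $e^{|V|}(1+\tau|\nabla\log u|^2)Z\leq e^VkZ$ in absolute value, and the bracket is again at least $e^VkZ$. Therefore
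\[
\int e^Vkw^2u^{-\theta}d\pi\leq2(\max f)^\eps .
\]
By the Cauchy--Schwarz inequality and $u^\theta\leq(\min f)^{-\eps}u$,
\[
J^2\leq\int e^Vkw^2u^{-\theta}d\pi\int e^Vku^\theta d\pi\leq2e^{\eps F}\int e^Vk\,d\mu .
\]
As $e\sqrt2<4$, the proof is complete.
\end{proof}

The measures $\mu$ and $\nu$ do not depend on $V$. We can therefore average over a random perturbation without knowing anything about them beyond their total mass.

\begin{proposition}\label{prop:hit}
Let $v$ be uniform on $S$, and let $(V_v)_{v\in S}$ be a measurable family of smooth functions. Let $0<\eta<\rho<1$ with $N\eta^2\geq8$, and let $\eps\in(0,1/4]$. Set
\begin{gather*}
b=1+\frac1N\sup_{v,x}|\nabla(U+V_v)(x)|,\\
m_1=\sup_x\E_v\big[e^{|V_v(x)|};\,|V_v(x)|>\sqrt\eps\big],\qquad
m_2=\sup_x\E_v\big[e^{V_v(x)};\,|v\cdot x|\geq\rho-\eta\big].
\end{gather*}
Then
\[
\P\Big(\sup_{t\leq T-1}|v\cdot X^{U+V_v}_t|\geq\rho\Big)\leq\frac{32b}{\eta}\,e^{\eps F/2}\big((1+F)m_1+Tm_2\big)^{1/2}.
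\]
\end{proposition}

\begin{proof}
Fix $v$ and let $\mathcal A=\{x:|v\cdot x|\geq\rho-\eta\}$. The semimartingale $v\cdot X^{U+V_v}_t$ has drift at most $b$ in absolute value. Its quadratic variation grows at rate at most $2/N$. Put $t_0=\eta/(2b)\leq1/2$. By Doob's inequality, the martingale part moves by $\eta/2$ within time $t_0$ with probability at most $8t_0/(N\eta^2)\leq1/2$.

Thus, once $|v\cdot X^{U+V_v}_t|\geq\rho$, the process remains in $\mathcal A$ for a further time $t_0$ with conditional probability at least $1/2$. Since $1-e^{-t_0}\geq t_0/2$, the probability in the statement, given $v$, is at most $4/t_0$ times the left side of Proposition \ref{prop:compare}. Apply that proposition and average over $v$, using Jensen's inequality, Fubini's theorem and \eqref{eq:mass}.
\end{proof}

The probability in Proposition \ref{prop:hit} depends only on the values of $V_v$ on $\{|v\cdot x|\leq\rho\}$. In the applications we may thus multiply $V_v$ by a cutoff in $v\cdot x$.

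\section{Proof of Theorem \ref{thm:spike}}\label{sec:spike}

Condition on $H^0$ and take $U=\beta H^0$, so that $F\leq CN$. Write $r=v\cdot x$. For fixed $x$, the variable $r$ has density at most $\sqrt N(1-r^2)^{(N-3)/2}$, and $\P(|r|\geq t)\leq2e^{-Nt^2/2}$. We use
\[
V_v(x)=\beta hNr^p\psi(r),\qquad \sqrt\eps=\beta hN^{1-p/2+p\alpha/2},
\]
where $0\leq\psi\leq1$ is a smooth cutoff equal to one on $[-\rho,\rho]$, and $\alpha>0$ is chosen below. Then
\begin{equation}\label{eq:choice}
|V_v(x)|>\sqrt\eps\ \Longrightarrow\ Nr^2\geq N^\alpha,\qquad\text{and}\qquad \eps F\leq Ch^2N^{3-p+p\alpha}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:spike}$(i)$]
We may assume $c>0$. Choose $\alpha\in(a,a_p)$. Then $3-p+p\alpha<\alpha$, so $\eps\to0$ and $\eps F=o(N^\alpha)$. Choose $c_1\in(c,\varphi(\rho))$. Then choose $\eta>0$ so small that $\varphi>c_1$ on $[\rho-\eta,\rho+\eta]\subset(0,1)$. Let $\psi$ vanish for $|r|\geq\rho+\eta$.

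Since $\varphi(r)\sim r^2/2$ at the origin, there is $\kappa>0$ with $\varphi(r)\geq\kappa r^2$ on $[0,\rho+\eta]$. For $|r|\leq\rho+\eta$, the density of $r$ multiplied by $e^{|V_v(x)|}$ is at most $C\sqrt Ne^{-N\varphi(|r|)}$. The region $|r|\geq\rho+\eta$, where $V_v=0$, has probability at most $C\sqrt Ne^{-c_1N}$. Hence
\[
m_1\leq C\sqrt Ne^{-\kappa N^\alpha},\qquad m_2\leq C\sqrt Ne^{-c_1N}.
\]
Proposition \ref{prop:hit} with $T=e^{cN}+1$ bounds the probability by $\exp(-\kappa N^\alpha/2+o(N^\alpha))$. This is at most $e^{-N^a}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spike}$(ii)$]
Choose $\alpha>0$ with $(p-1)\alpha<p-3-2\vartheta$. By \eqref{eq:choice}, again $\eps\to0$ and $\eps F=o(N^\alpha)$. Let $\rho=\delta N^{-\vartheta/(p-2)}$, where $\delta\in(0,1)$ satisfies $\beta(2\delta)^{p-2}\leq1/8$. Take $\eta=\rho/2$, and let $\psi$ vanish for $|r|\geq2\rho$, with $|\psi'|\leq2/\rho$. Then $|V_v(x)|\leq Nr^2/8$, and $b/\eta$ is bounded by a power of $N$. The Gaussian tail of $r$ gives
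\[
m_1\leq Ce^{-N^\alpha/4},\qquad m_2\leq Ce^{-N\rho^2/16}.
\]
Here $N\rho^2=\delta^2N^{1-2\vartheta/(p-2)}$ grows like a positive power of $N$. Proposition \ref{prop:hit} with $T=e^{N\rho^2/32}+1$ finishes the proof.
\end{proof}

\section{The 1-RSB phase}\label{sec:1rsb}

Throughout this section $\xi$ is nondegenerate 1-RSB and $p\geq4$. We abbreviate $\xi'=\xi'(1)$ and $\xi''=\xi''(1)$ when no argument is shown. By the standard net bound on the injective norm of a Gaussian tensor, there is $C$ such that, with probability at least $1-e^{-N}$,
\begin{equation}\label{eq:smooth}
H\text{ and its derivatives up to order three have norm at most $CN$ on the unit ball.}
\end{equation}

\subsection{A critical point as a planted direction}

For $v\in S$, let $y(v)=(E(v),R(v))$, where $NE(v)=H(v)$ and $NR(v)$ is the radial derivative of $H$ at $v$. The spherical Hessian at $v$ equals $N(A-R(v)I)$, where $NA$ is the tangential block of the Euclidean Hessian. Differentiating the covariance shows that $y(v)$, $\nabla H(v)$ and $A$ are independent. The gradient has covariance $N\xi'I$. The matrix $A$ is a GOE matrix of size $N-1$ with off-diagonal variance $\xi''/N$. The vector $y(v)$ has covariance $\Sigma/N$, where
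\[
\Sigma=\begin{pmatrix}1&\xi'\\ \xi'&\xi'+\xi''\end{pmatrix}.
\]
Let $\mathcal Y$ be the range of $\Sigma$, which is a line for a pure model and $\mathbb R^2$ otherwise. Let $\Sigma^+$ be the pseudo-inverse of $\Sigma$.

Let $H'$ be a copy of $H$, and let $y'(v)$ be the corresponding vector. By Gaussian regression, the law of $H$ given $y(v)=y$ and $\nabla H(v)=0$ is the law of $H^{y,v}=H'+W^{y,v}$, where, with $r=v\cdot x$,
\begin{equation}\label{eq:W}
W^{y,v}(x)=N\big(\xi(r),r\xi'(r)\big)\cdot\Sigma^+\big(y-y'(v)\big)-\frac{\xi'(r)}{\xi'(1)}\,x\cdot\nabla H'(v).
\end{equation}
If $H'$ satisfies \eqref{eq:smooth} and $y$ stays in a bounded set, then $W^{y,v}$ also satisfies \eqref{eq:smooth}, with a larger constant. Moreover,
\begin{equation}\label{eq:Wbound}
|W^{y,v}(x)|\leq CN|r|^{p-1}Y_x(v)\leq CN|r|^{3},\qquad Y_x(v):=|v\cdot x|+\frac{|x\cdot\nabla H'(v)|}N .
\end{equation}

Put $R_\infty=2\sqrt{\xi''}$. Let $\Phi(R)$ be the integral of $t\mapsto\log|R-t|$ against the semicircle law on $[-R_\infty,R_\infty]$, and define
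\[
\Theta(y)=\tfrac12-\tfrac12\log\xi'+\Phi(R)-\tfrac12\,y\cdot\Sigma^+y,\qquad y=(E,R)\in\mathcal Y .
\]
Let $\Psi(H,v)\geq0$ be a measurable functional that is invariant under simultaneous rotations of $H$ and $v$. The Kac--Rice formula \cite[Chapter 6]{AW} reads
\begin{equation}\label{eq:KR}
\E\sum_{v:\nabla H(v)=0}\Psi(H,v)=\omega_N\int_{\mathcal Y}e^{N\Theta(y)}\,\E\Big[e^{-N\Phi(R)}|\det(R-A)|\,\Psi(H^{y,v},v)\Big]dy .
\end{equation}
The constant $\omega_N$ lies between $N^{-C}$ and $N^C$. Indeed, the area of $S$, the density of the gradient at zero and the factor $N^{N-1}$ from the Hessian multiply to $(e/\xi')^{N/2}$, up to powers of $N$. On the right side of \eqref{eq:KR}, we are free to take $v$ uniform and independent of $H'$.

Set $y_*=(E_*,R_*)=\Sigma(\gamma,\chi)^{\mathsf T}$. Since $\chi L(0)\xi'=1$, we have $R_*=\chi^{-1}+\chi\xi''$. The condition $g''(1)>0$ says that $\chi^2\xi''<1$. Hence $R_*>R_\infty$, and we fix $\delta_0>0$ with $R_*-4\delta_0>R_\infty$.

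\begin{lemma}\label{lem:theta}
There is $c_0>0$ such that
\[
\Theta(y)\leq-\gamma(E-E_*)-c_0|y-y_*|^2\quad\text{for all }y\in\mathcal Y .
\]
If $|y-y_*|\leq\delta_0$, then also $\Theta(y)\geq-\gamma(E-E_*)-C|y-y_*|^2$.
\end{lemma}

\begin{proof}
The function $\Phi$ is $C^1$. Its second derivative equals $1/(2\xi'')$ on $(-R_\infty,R_\infty)$ and is negative outside $[-R_\infty,R_\infty]$. So $\Phi(R)-R^2/(4\xi'')$ is concave. On $\mathcal Y$ we have $R^2\leq(\xi'+\xi'')\,y\cdot\Sigma^+y$, and $\xi'<\xi''$. Hence $R^2/(4\xi'')-\frac12y\cdot\Sigma^+y$ is negative definite, and $\Theta$ is strongly concave. It is smooth on $\{|y-y_*|\leq\delta_0\}$.

It remains to find its value and differential at $y_*$. The formula for the Stieltjes transform of the semicircle law gives $\Phi'(R_*)=\chi$ and $\Phi(R_*)=-\log\chi+\chi^2\xi''/2$. Therefore $d\Theta=\chi\,dR-(\gamma\,dE+\chi\,dR)=-\gamma\,dE$ at $y_*$. Finally,
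\[
\Theta(y_*)=\tfrac12-\tfrac12\log(\chi^2\xi')+\tfrac12\chi^2\xi''-\tfrac12(\gamma E_*+\chi R_*)
=\tfrac12\Big(\log(1+z)-\frac z{1+z}-\gamma^2\Big),
\]
which vanishes by \eqref{eq:z}.
\end{proof}

We will use three standard facts about the GOE.
\begin{enumerate}
\item[(G1)] $\P(\|A\|>R_\infty+\delta_0)\leq e^{-c_1N}$ for some $c_1>0$.
\item[(G2)] $\E\det(R-A)^2\leq e^{2N\Phi(R)+o(N)}$, uniformly for $R$ in compact sets.
\item[(G3)] Uniformly for $|R-R_*|\leq\delta_0$, we have $\E\det(R-A)^2\leq Ce^{2N\Phi(R)}$, and the variable $\log|\det(R-A)|-N\Phi(R)$ is bounded in probability.
\end{enumerate}
Fact (G1) is Gaussian concentration for the operator norm. For (G2) and (G3), bound $t\mapsto\log|R-t|$ from above by a smooth Lipschitz function. The corresponding linear statistic is sub-Gaussian with bounded variance proxy \cite[Section 2.3]{AGZ}, and (G2) follows from Wigner's theorem. For (G3), the majorant can be taken equal to $\log|R-t|$ on $\{|t|\leq R_\infty+\delta_0\}$. The mean of the linear statistic is then $N\Phi(R)+O(1)$ by \cite{Joh}, and one concludes with (G1).

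\subsection{The top of the landscape}

For real $d$, let $\mathcal C(d)$ be the set of critical points $\sigma$ of $H$ with $H(\sigma)\geq NE_*-d$.

\begin{lemma}\label{lem:top}
There are $\delta,C>0$ such that, for each $a\in(0,1)$, the following hold with probability tending to one.
\begin{enumerate}
\item[(i)] Every $\sigma\in\mathcal C(\delta N)$ satisfies $|y(\sigma)-y_*|\leq\delta_0$, and $M_N\leq NE_*+N^a$.
\item[(ii)] For every $d\in[N^a,\delta N]$, the set $\mathcal C(d)$ has at most $e^{Cd}$ elements, and every $x$ with $H(x)\geq NE_*-d$ lies within distance $C\sqrt{d/N}$ of $\mathcal C(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:smooth}, we need only count critical points with $y$ in a fixed compact set. We apply \eqref{eq:KR}, Lemma \ref{lem:theta} and the Cauchy--Schwarz inequality. By (G2), the expected number of $\sigma\in\mathcal C(\delta N)$ with $|y(\sigma)-y_*|>\delta_0$ is at most $e^{N(\gamma\delta-c_0\delta_0^2)+o(N)}$. By (G1) and (G2), the expected number with $\|A\|>R_\infty+\delta_0$ is at most $e^{N(\gamma\delta-c_1/2)+o(N)}$. For small $\delta$, with high probability there are no points of either kind. The Hessian at each point of $\mathcal C(\delta N)$ is then at most $-2\delta_0N$.

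By (G3), for every real $d$,
\begin{equation}\label{eq:count}
\E\#\{\sigma\in\mathcal C(d):|y(\sigma)-y_*|\leq\delta_0\}\leq N^Ce^{\gamma d}.
\end{equation}
The choice $d=-N^a$ completes the proof of (i). Markov's inequality along the values $d=2^jN^a$ gives the cardinality bound in (ii).

By \eqref{eq:smooth}, there is a constant $r_0>0$ such that
\begin{equation}\label{eq:concave}
H(x)\leq H(\sigma)-\tfrac12\delta_0N\operatorname{dist}(x,\sigma)^2\quad\text{if }\sigma\in\mathcal C(\delta N)\text{ and }\operatorname{dist}(x,\sigma)\leq r_0 .
\end{equation}
Decrease $\delta$ so that $4\delta<\delta_0r_0^2$. Suppose $H(x)\geq NE_*-d$. Let $\sigma$ maximize $H$ on the connected component of $\{H\geq NE_*-d\}$ that contains $x$. Then $\sigma\in\mathcal C(d)$, and $H(\sigma)\leq NE_*+d$ by (i). By \eqref{eq:concave}, this component does not meet the sphere of radius $r_0$ around $\sigma$. Using \eqref{eq:concave} once more, we get $\operatorname{dist}(x,\sigma)^2\leq4d/(\delta_0N)$.
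\end{proof}

We also need a lower bound on $M_N$ with error $N^a$, which is finer than the Parisi formula provides. To get it, we show that a planted critical point can be beaten only by points that are almost orthogonal to it. The next lemma deals with macroscopic overlaps.

We use the Parisi formula of Chen and Sen \cite[Theorem 1]{ChenSen} in the following form. For a mixture $\zeta$ with terms of degree at least two, and an external field of strength $h$, the maximum divided by $N$ converges to the minimum of
\begin{equation}\label{eq:CS}
\frac12\Big[h^2K(0)+\int_0^1\Big(\zeta''(q)K(q)+\frac1{K(q)}\Big)dq\Big]
\end{equation}
over positive, nonincreasing, concave functions $K$ on $[0,1]$.

\begin{lemma}\label{lem:band}
Fix $r\in(-1,1)$ and let $y=y_N\to y_*$. Then
\[
\frac1N\max_{x\in S:\,v\cdot x=r}H^{y,v}(x)\leq E_*-\frac\gamma2g(|r|)+o(1)\quad\text{in probability.}
\]
\end{lemma}

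\begin{proof}
Write $x=rv+\sqrt{1-r^2}\,x'$, where $x'$ is a unit vector orthogonal to $v$. On this slice, $H^{y,v}$ has mean $N(\gamma\xi(r)+\chi r\xi'(r))+o(N)$. Up to an additive constant of order one, its covariance divided by $N$ is
\[
\xi\big(r^2+(1-r^2)q\big)-(1-r^2)\frac{\xi'(r)^2}{\xi'(1)}\,q,
\]
where $q$ is the overlap of the two vectors $x'$. The constant term in $q$ contributes $O(\sqrt N)$ to the maximum. By rotation invariance, the linear term acts as an external field with $h^2=(1-r^2)\big(\xi'(r^2)-\xi'(r)^2/\xi'(1)\big)$. The higher terms form a mixture $\zeta$ with $\zeta''(q)=(1-r^2)^2\xi''(t)$, where $t=r^2+(1-r^2)q$.

Put $\varrho=|r|$ and take $K(q)=L(\max(\varrho,t))/(1-r^2)$ in \eqref{eq:CS}. The limiting maximum is at most
\[
B:=\gamma\xi(r)+\chi r\xi'(r)+\frac12\Big[\Big(\xi'(\varrho)-\frac{\xi'(r)^2}{\xi'(1)}\Big)L(\varrho)+\frac{\varrho(1-\varrho)}{L(\varrho)}+\int_\varrho^1\Big(\xi''(t)L(t)+\frac1{L(t)}\Big)dt\Big].
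\]
We have the identities
\begin{gather*}
\int_0^\varrho\xi''(t)L(t)dt=\xi'(\varrho)L(\varrho)+\gamma\xi(\varrho),\\
\int_0^\varrho\frac{dt}{L(t)}=\frac\varrho{L(0)}+\gamma\big(g(\varrho)+\xi(\varrho)\big).
\end{gather*}
At $\varrho=1$, both right sides equal $E_*$. Substituting them into $B$, and using $\xi(r)\leq\xi(\varrho)$ and $1/\xi'(1)=\chi L(0)$, we find
\[
B-E_*\leq-\frac\gamma2g(\varrho)+\Big[\chi r\xi'(r)-\frac{\chi L(0)L(\varrho)}2\xi'(r)^2\Big]+\frac{\varrho(1-\varrho)}{2L(\varrho)}-\frac\varrho{2L(0)} .
\]
The bracket is at most $\chi\varrho^2/(2L(0)L(\varrho))$. Since $\chi\varrho+(1-\varrho)L(0)=L(\varrho)$, this bound cancels the last two terms.
\end{proof}

\begin{proposition}\label{prop:lower}
For every $a\in(0,1)$, we have $M_N\geq NE_*-N^a$ with probability tending to one.
\end{proposition}

\begin{proof}
As $a$ is arbitrary, it suffices to prove the bound with $2N^a$ in place of $N^a$. Choose a set $\mathcal Y_N\subset\mathcal Y$ of Lebesgue measure at least $N^{-2}$ on which
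\[
N^a\leq N(E_*-E)\leq N^a+1\qquad\text{and}\qquad|y-y_*|\leq CN^{a-1}.
\]
By Lemma \ref{lem:theta}, $N\Theta(y)\geq\gamma N^a-o(N^a)$ on $\mathcal Y_N$.

Almost surely $H$ has at most two global maximizers; apply \cite[Lemma 2.6]{KP} on $S$, or on projective space if $\xi$ is even. Use \eqref{eq:KR} with $\Psi$ the indicator that $v$ is a global maximizer. The left side is at most $2$. By (G3), the weight $e^{-N\Phi(R)}|\det(R-A)|$ exceeds $e^{-\gamma N^a/2}$ with probability $1-o(1)$. Hence there is $y=y_N\in\mathcal Y_N$ such that
\begin{equation}\label{eq:nottop}
\P(v\text{ is a global maximizer of }H^{y,v})\to0 .
\end{equation}

We claim that, for a large constant $C_1$, with probability tending to one,
\begin{equation}\label{eq:claim}
H^{y,v}(x)\leq NE=H^{y,v}(v)\quad\text{whenever }|v\cdot x|\geq C_1N^{(a-1)/2}.
\end{equation}
Assume this for the moment. By \eqref{eq:nottop}, with high probability there is a point $x$ with $H^{y,v}(x)>NE$, and \eqref{eq:claim} gives $|v\cdot x|<C_1N^{(a-1)/2}$. At this point $|W^{y,v}(x)|\leq CN^{(3a-1)/2}=o(N^a)$ by \eqref{eq:Wbound}. So $H'(x)\geq NE_*-2N^a$. Since $H'$ has the law of $H$, the proposition follows.

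We prove \eqref{eq:claim} by cases on $r=v\cdot x$. We take $v$ uniform and independent of $H'$, and we assume that $H'$ satisfies \eqref{eq:smooth} and the conclusions of Lemma \ref{lem:top}.

\textbf{Case I}: $|r|\leq\rho_0$, for a small constant $\rho_0$. Let $d_j=2^jN^a\leq\delta N$. The set $\mathcal C(d_j)$ of $H'$ has at most $e^{Cd_j}$ elements and is independent of $v$. A union bound shows that, with high probability, $|v\cdot\sigma|\leq C\sqrt{d_j/N}$ for all $j$ and all $\sigma\in\mathcal C(d_j)$. By Lemma \ref{lem:top}(ii), there is then a constant $C_2$ such that
\[
H'(x)\geq NE_*-d\ \Longrightarrow\ |v\cdot x|\leq C_2\sqrt{d/N},\qquad N^a\leq d\leq\delta N/2 .
\]
If $H^{y,v}(x)>NE$, then by \eqref{eq:Wbound} this applies with $d=2N^a+CN|r|^3$, provided $\rho_0$ is small. We obtain $|r|\leq C(N^{(a-1)/2}+|r|^{3/2})$. For small $\rho_0$ the last term can be absorbed on the left. Thus $|r|<C_1N^{(a-1)/2}$.

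\textbf{Case II}: $|r|\geq1-\eta_0$, for a small constant $\eta_0$. The gradient of $H^{y,v}$ vanishes at $v$. By (G1), its Hessian at $v$ is at most $-2\delta_0N$ with high probability. As in \eqref{eq:concave}, the point $v$ then maximizes $H^{y,v}$ on a cap of fixed radius. If $\xi$ is even, so is $H^{y,v}$, and the same bound holds near $-v$. If $\xi$ is not even, then in probability
\[
\frac{H^{y,v}(-v)}N\to\sum_kc_k^2(-1)^k(\gamma+k\chi)<\sum_kc_k^2(\gamma+k\chi)=E_* .
\]
The gradient bound in \eqref{eq:smooth} then gives \eqref{eq:claim} on a cap of fixed radius around $-v$.

\textbf{Case III}: $\rho_0\leq|r|\leq1-\eta_0$. On this range $g(|r|)$ is bounded below by a positive constant. The maximum of $H^{y,v}/N$ over a slice is Lipschitz in $r$ on this range, by \eqref{eq:smooth}. So \eqref{eq:claim} follows from Lemma \ref{lem:band}, applied at finitely many values of $r$.
\end{proof}

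\subsection{The dynamics}

To apply Proposition \ref{prop:hit} to the perturbation \eqref{eq:W}, we need a Gaussian tail for the variable $Y_x(v)$ in \eqref{eq:Wbound}.

\begin{lemma}\label{lem:tail}
There are $\kappa,C>0$ such that, with probability at least $1-2e^{-N}$ for large $N$, the field $H'$ satisfies \eqref{eq:smooth} and
\[
\P_v\big(Y_x(v)\geq t\big)\leq Ce^{-\kappa Nt^2}\quad\text{for all }x\in S\text{ and }t\geq0 .
\]
\end{lemma}

\begin{proof}
Under \eqref{eq:smooth}, the map $v\mapsto x\cdot\nabla H'(v)/N$ is $C$-Lipschitz. By concentration on the sphere, it suffices to show that its mean is at most $N^{-1/2}$ in absolute value. That mean equals $x\cdot\Gamma/N$, where
\[
\Gamma=\int\nabla H'(v)\,dv=(N-1)\int H'(v)\,v\,dv .
\]
The vector $\Gamma$ is an isotropic Gaussian. Each coordinate has variance $(N-1)^2\,\E[r\xi(r)]$, where $r$ is the overlap of two independent uniform points. This variance is at most $N^2\E|r|^5\leq CN^{-1/2}$. Hence $\P(|\Gamma|>\sqrt N)\leq e^{-N}$ for large $N$.
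\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\rho$ is as small as we wish. Fix $\alpha\in(a,a_p)$. For $v\in S$, let
\[
\mathsf p(H,v)=\P\Big(\sup_{t\leq e^{cN}}|v\cdot X^{\beta H}_t|\geq\rho/2\,\Big|\,H\Big),
\]
where $c$ is chosen below. The initial law is uniform, so $\mathsf p$ is invariant under simultaneous rotations.

We first bound $\mathsf p$ under the conditioned law. Fix $y$ with $|y-y_*|\leq\delta_0$, and fix $H'$ in the event of Lemma \ref{lem:tail}. Let $v$ be uniform. Take
\[
U=\beta H',\qquad V_v(x)=\beta W^{y,v}(x)\,\psi(v\cdot x),
\]
where $0\leq\psi\leq1$ is smooth, equals one on $[-\rho/2,\rho/2]$, and vanishes outside $[-\rho,\rho]$. Write $Y=Y_x(v)\geq|v\cdot x|$. By \eqref{eq:Wbound}, there is $C_3$ depending only on $\xi$ and $\beta$ such that
\[
|V_v(x)|\leq C_3NY^p\qquad\text{and}\qquad|V_v(x)|\leq C_3\rho^{p-2}NY^2\leq\tfrac14\kappa NY^2,
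\]
where the last inequality holds for small $\rho$. Lemma \ref{lem:tail} gives
\[
\E_v\big[e^{\kappa NY^2/4};\,Y\geq t\big]\leq Ce^{-\kappa Nt^2/2}.
\]

We apply Proposition \ref{prop:hit} at level $\rho/2$, with $\eta=\rho/4$ and $\sqrt\eps=C_3N^{1-p/2+p\alpha/2}$. If $|V_v(x)|>\sqrt\eps$, then $NY^2\geq N^\alpha$. Therefore
\[
m_1\leq Ce^{-\kappa N^\alpha/2},\qquad m_2\leq Ce^{-\kappa N\rho^2/32}.
\]
We also have $b\leq C$ and $F\leq CN$. Since $\alpha<a_p$, it follows that $\eps\to0$ and $\eps F\leq CN^{3-p+p\alpha}=o(N^\alpha)$. Choose $c=\kappa\rho^2/64$ and $T=e^{cN}+1$. Adding the probability that $H'$ fails the conclusion of Lemma \ref{lem:tail}, we obtain for large $N$
\begin{equation}\label{eq:planted}
\sup_{|y-y_*|\leq\delta_0}\E\,\mathsf p(H^{y,v},v)\leq e^{-\kappa N^\alpha/5}.
\end{equation}

We now return to the original model. Let $\mathcal C'$ be the set of $\sigma\in\mathcal C(2N^a)$ with $|y(\sigma)-y_*|\leq\delta_0$. Apply \eqref{eq:KR}, Lemma \ref{lem:theta}, the Cauchy--Schwarz inequality and (G3). Using $\mathsf p^2\leq\mathsf p$ and \eqref{eq:planted}, we get
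\[
\E\sum_{\sigma\in\mathcal C'}\mathsf p(H,\sigma)\leq N^Ce^{2\gamma N^a}e^{-\kappa N^\alpha/10}\longrightarrow0 .
\]
By Lemma \ref{lem:top}(i), $\mathcal C'=\mathcal C(2N^a)$ with high probability. Thus, with probability tending to one, $|\sigma\cdot X^{\beta H}_t|<\rho/2$ for all $\sigma\in\mathcal C(2N^a)$ and all $t\leq e^{cN}$.

Finally, by Proposition \ref{prop:lower}, with high probability every point with energy at least $M_N-N^a$ has energy at least $NE_*-2N^a$. By Lemma \ref{lem:top}(ii), every such point lies within distance $CN^{(a-1)/2}=o(1)$ of $\mathcal C(2N^a)$. Its overlap with $X^{\beta H}_t$ is therefore less than $\rho$ in absolute value.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mixing}]
Let $\sigma^1,\sigma^2,\dots$ be the critical points of $H$, listed by decreasing energy. We use two known results on the pure model.

First, by Subag \cite[Theorem 1]{Sub17}, for large $\beta$ there is $q_*>0$ with the following property. For every $\delta>0$ there is $k$ such that, for large $N$ and with probability at least $1-\delta$, the set
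\[
D=\bigcup_{i\leq k}\{x:|\sigma^i\cdot x|\geq q_*/2\}
\]
has Gibbs mass at least $1-\delta$. Second, by Subag and Zeitouni \cite[Theorem 1]{SZ}, the difference $M_N-H(\sigma^k)$ is bounded in probability for fixed $k$.

Apply Theorem \ref{thm:main} with $\rho=q_*/2$. It gives $c>0$, not depending on $k$, such that the conditional probability given $H$ that $X^{\beta H}$ visits $D$ by time $e^{cN}$ tends to zero in probability. Hence, with probability at least $1-\delta-o(1)$, the infimum in the corollary is at least $1-2\delta$. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
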